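\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,enumerate}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem*{thm}{Theorem}
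\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\newtheorem*{defn}{Definition}
\let\leq=\leqslant
\let\geq=\geqslant

\begin{document}

\title{Fixed vectors and induced modules for Iwasawa algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $kG$ be the Iwasawa algebra of a compact $p$-adic analytic group over a field of characteristic $p$. We prove that every critical $kG$-module is, up to modules of smaller dimension, induced from a unique cuspidal pair $(\fk,V)$. Here $\fk$ is a Lie subalgebra and $V$ is a module for its normaliser on which $\fk$ acts trivially. If the module is a subquotient of $k[[G/H]]$, then $\fk$ contains a conjugate of the Lie algebra of $H$. There is no restriction on $p$, on $G$ or on the closed subgroup $H$. As a consequence we obtain a structure theorem for all one-sided ideals of $kG$ that are invariant under an arbitrary compact $p$-adic analytic group $\Gamma$ of automorphisms. When $G$ is uniform and $\Lie G$ has no trivial $\Lie\Gamma$-composition factor, the characteristic support of such an ideal is exactly a finite union of linear subspaces coming from invariant subalgebras. We also determine which permutation modules attached to Lie subalgebras are just infinite.
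\end{abstract}

\maketitle

\section{Introduction}

\subsection{Invariant ideals and permutation modules}
Let $G$ be a compact $p$-adic analytic group with Lie algebra $\fg$, let $k$ be a field of characteristic $p$, and let $kG$ be the completed group algebra. A basic problem, posed in \cite[\S 6]{AB}, asks whether two-sided ideals of $kG$ have any source other than closed normal subgroups and central elements.

Building on \cite{AWZ}, Ardakov and Wadsley \cite{AW} widened the problem to one-sided ideals $I$ that are invariant under a group $\Gamma$ of automorphisms of $G$. For uniform groups and a proper non-zero $I$, they showed that one component of the characteristic support of $kG/I$ lies in a linear subspace determined by the action. This bounds the height of $I$ from below. Ardakov \cite{A2} then found all prime ideals when $G$ is nilpotent and $p$-valued. He also proved that the permutation module attached to a maximal parabolic subgroup of the second congruence subgroup of $\SL_n(\Zp)$ is just infinite. For abelian $G$, Chai's rigidity theorem \cite{Ch} shows that invariant primes come from subgroups when $\fg$ has no trivial composition factor. For work on prime ideals in characteristic zero, see \cite{JW,M}.

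Each of these results in characteristic $p$ concerns the submodules of a \emph{permutation module} $k[[G/H]]=kG\otimes_{kH}k$. Indeed, the $\Gamma$-invariant left ideals of $kG$ are the submodules of $k[[(G\rtimes\Gamma)/\Gamma]]$. In this paper we describe the subquotients of $k[[G/H]]$ for all $G$ and all closed subgroups $H$. We use left modules; the map $g\mapsto g^{-1}$ translates everything to the right.

\subsection{Cuspidal pairs}\label{Pairs}
Let $\delta$ denote canonical dimension. A non-zero finitely generated module $M$ is \emph{critical} if every proper quotient has dimension less than $\delta(M)$. Two critical modules are \emph{similar} if they have isomorphic non-zero submodules. Every finitely generated module has a finite filtration with critical factors. When $G$ is abelian, similarity classes of critical modules correspond to prime ideals.

A subalgebra $\fk$ of $\fg$ \emph{fixes} a vector, or \emph{acts trivially} on a module, if some closed subgroup with Lie algebra $\fk$ does so. We write $N_G(\fk)$ for the stabiliser of $\fk$ under the adjoint action.

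\begin{defn}
A \emph{cuspidal pair} $(\fk,V)$ consists of a subalgebra $\fk$ of $\fg$ and a critical $kN_G(\fk)$-module $V$ such that
\begin{enumerate}[{(}i{)}]
\item $\fk$ acts trivially on $V$, and
\item no module similar to $V$ has a non-zero vector whose stabiliser has dimension greater than $\dim\fk$.
\end{enumerate}
We put $\Ind(\fk,V):=kG\otimes_{kN_G(\fk)}V$.
\end{defn}

\subsection{Main results}
Our first theorem reduces all critical modules to cuspidal pairs.

\begin{MainThm}\label{ThmA}
The module $\Ind(\fk,V)$ is critical for every cuspidal pair $(\fk,V)$. Every critical $kG$-module is similar to a module of this form, and the pair is unique up to conjugation by $G$ and similarity of $V$.
\end{MainThm}

This is analogous to Fernando's reduction of simple weight modules to cuspidal ones \cite{F}, but here $\fg$ and $\fk$ are arbitrary. The second theorem says that the pair detects fixed vectors, even after passage to a subquotient.

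\begin{MainThm}\label{ThmB}
Let $H$ be a closed subgroup of $G$, and let $M$ be a subquotient of a finitely generated $kG$-module that is generated by $H$-fixed vectors. Then $M$ has a finite filtration in which each factor is isomorphic to a non-zero submodule of $\Ind(\fk,V)$, for some cuspidal pair with $\Lie H\subseteq\fk$.
\end{MainThm}

Thus all constituents of $k[[G/H]]$ are accounted for by the subalgebras between $\Lie H$ and $\fg$ and by their normalisers. The modules $V$ are free parameters in this description. For $G=\Zp^n$ and $\fk=0$ they correspond to the faithful prime ideals of a power series ring.

\subsection{Consequences for invariant ideals}
Applied to $G\rtimes\Gamma$, Theorem \ref{ThmB} gives a structure theorem for every $\Gamma$-invariant one-sided ideal $I$, with no hypothesis on the action or on $I$: see Theorem \ref{Ideals}. For uniform $G$ we record three special cases.
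\begin{itemize}
\item If $\fg$ has no trivial $\Lie\Gamma$-composition factor, then \emph{every} component of the characteristic support of $kG/I$ is \emph{equal} to the linear subspace defined by a $\Lie\Gamma$-stable subalgebra (Corollary \ref{Support}). Compare \cite[Theorem 4.8]{AW}.
\item If $\fg$ is simple, then every non-zero two-sided ideal of $kG$ has finite codimension (Corollary \ref{Support}).
\item The permutation module attached to a proper subalgebra $\fh$ is just infinite if and only if $\fh$ is maximal (Theorem \ref{JustInf}). This contains \cite[Theorem D]{A2}.
\end{itemize}

\subsection{An outline of the paper}
Section \ref{Prelim} collects standard facts. In Section \ref{Types} we localise a critical module $M$ away from the modules of smaller dimension and apply Clifford theory to the resulting hull $E$. This produces a conjugacy class $X$ of subspaces of $\fg$, and an action of the locally constant functions $C(X)$ on $E$. Actions of such function algebras were used in \cite{A1} to study the control of ideals.

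The hull is not finitely generated in general, and a system of imprimitivity on it need not come from an induced module. The main step, in Section \ref{Bounded}, is to find a finitely generated submodule that is stable under $C(X)$. To do so we regard a lattice $A\subset\fg$ as an abelian group, and encode the action of $C(X)$ in a module of power series over $A\rtimes U$, where $U$ is open in $G$. Multiplication by $p$ on $A$ gives this group a Frobenius endomorphism, which $G$ itself lacks. We combine it with purity and the Artin--Rees property to bound the coefficients of the power series.

In Section \ref{Class} we show that the members of $X$ are subalgebras which act trivially on the corresponding fibres, and we prove Theorems \ref{ThmA} and \ref{ThmB}. The applications are in Section \ref{Appl}. Statements are referred to by the number of their subsection.

\section{Dimension, filtrations and imprimitivity}\label{Prelim}

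\subsection{Canonical dimension}\label{Dim}
We may assume that $e:=\dim G$ is positive. Fix an open normal uniform subgroup $G_0$ of $G$. Put $\Lambda=\log G_0$ and $G_n=\exp(p^n\Lambda)$, and let $\fm$ be the maximal ideal of $kG_0$. We use the basic theory of uniform groups \cite{DDMS} freely. In particular $[G_a,G_b]\subseteq G_{a+b}$, the cosets of $G_n$ in $G_0$ correspond to those of $p^n\Lambda$ in $\Lambda$, the logarithm gives $G_a/G_{2a}\cong p^a\Lambda/p^{2a}\Lambda$, and
\begin{equation}\label{powers}
\fm^{ep^n}\subseteq (G_n-1)kG_0\subseteq\fm^{p^n}.
\end{equation}
The letter $q$ always denotes a power of $p$.

The ring $kG$ is Auslander--Gorenstein. A non-zero finitely generated module $M$ has a grade $j(M)=\min\{i:\Ext^i(M,kG)\neq0\}$ and a dimension $\delta(M)=e-j(M)$; we put $\delta(0)=-1$. The number $\delta(M)$ is the Krull dimension of $\gr_\fm M$. It is exact and finitely partitive, it is unchanged by restriction to an open subgroup, and $\delta(M)\leq0$ if and only if $\dim_kM<\infty$. See \cite[\S 5]{AB}. A module is \emph{pure} if all its non-zero submodules have the same grade. Critical modules are pure and uniform, and every non-zero module has a critical submodule.

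Over an Auslander--Gorenstein ring $S$, purity of $M$ is equivalent to the vanishing of $\Ext^i(\Ext^i(M,S),S)$ for $i\neq j(M)$ \cite{Bj}. So grade and purity are preserved by an extension of such rings that is faithfully flat on both sides. This applies to polynomial extensions, and to $kL\subseteq kG$ for a closed subgroup $L$. In particular $\Ind_L^GV:=kG\otimes_{kL}V$ has dimension $\delta(V)+\dim G/L$ when $V\neq0$.

\subsection{Adic filtrations}\label{Filt}
Let $K$ be a closed normal subgroup of a pro-$p$ group $\Pi$. Suppose that $K$ and $\Pi/K$ are uniform and that $\Pi$ acts trivially on $K/K^p$. Then $S=k\Pi$ is complete with respect to $J=(K-1)S$, and $\gr_JS$ is a polynomial ring in $\dim K$ central variables over $k(\Pi/K)$. Hence $\gr_JS$ is Auslander regular and the filtration is Zariskian. We put $J^n=S$ for $n\leq0$.

A descending filtration $F^\bullet$ of a finitely generated module $M$ by submodules, with $JF^n\subseteq F^{n+1}$, is \emph{good} if $J^{n+c}M\subseteq F^n\subseteq J^{n-c}M$ for some $c$ and all $n$.

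\begin{lem}
Let $M$ be a finitely generated $S$-module.
\begin{enumerate}[{(}a{)}]
\item (Artin--Rees) A good filtration induces good filtrations on all subquotients.
\item For a good filtration, $\gr M$ is finitely generated and $j_{\gr S}(\gr M)=j_S(M)$.
\item If $M$ is pure, then $\gr M$ is pure for some good filtration.
\end{enumerate}
\end{lem}
\begin{proof}
These results are in \cite{Bj} and \cite[Chapters II and III]{LV}. We recall the reason for (c). Let $j=j(M)$, and give $N=\Ext^j(M,S)$ a good filtration. Then $M$ embeds in $\Ext^j(N,S)$. Since $\gr N$ has grade $j$, the module $\Ext^j(N,S)$ has a good filtration whose graded module embeds in the pure module $\Ext^j(\gr N,\gr S)$.
\end{proof}

\subsection{Systems of imprimitivity}\label{Imprim}
For a profinite set $Y$, let $C(Y)$ be the algebra of locally constant functions $Y\to k$. If $G$ acts on $Y$, an \emph{action} of $C(Y)$ on a $kG$-module will always be required to satisfy two conditions: $g(fw)=(gf)(gw)$ for $g\in G$, and each $f$ acts $kG_n$-linearly for $n$ large. It follows that a $C(Y)$-stable subspace generates a $C(Y)$-stable $kG$-submodule. A vector $w$ is \emph{supported at} $o\in Y$ if $fw=f(o)w$ for all $f$. These vectors form the \emph{fibre} at $o$.

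The next lemma is the dual of the usual description of equivariant sheaves on a homogeneous space \cite{BZ}.

\begin{lem}
Let $L$ be a closed subgroup and let $C(G/L)$ act on a finitely generated $kG$-module $N$. Then the fibre $V$ at the base point is a finitely generated $kL$-module, and $\Ind_L^GV\to N$ is an isomorphism. Moreover $N/(G_n-1)N$ is a direct sum indexed by $G_n\backslash G/L$, and the summand at the base point is $V/((L\cap G_n)-1)V$.
\end{lem}
\begin{proof}
Each $f$ acts continuously on $N$, so $C(G/L)$ acts on the continuous dual $\pi$, which is a smooth representation. Let $\pi_o$ be its stalk at the base point, so that $V$ is dual to $\pi_o$. The natural map from $\pi$ to the smooth induction of $\pi_o$ is $C(G/L)$-linear and bijective on every stalk, so it is bijective. Dually, $N$ is the completed induction of $V$. The formula for coinvariants follows. It shows that $V/((L\cap G_0)-1)V$ is finite dimensional, so $V$ is finitely generated by Nakayama's Lemma.
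\end{proof}

Conversely, $C(G/L)$ acts on $\Ind_L^GV$ with fibre $V$. If $\Ind_L^GV$ is critical, then so is $V$, by \S\ref{Dim}.

\section{The subspaces attached to a critical module}\label{Types}

\subsection{Hulls and atoms}\label{Hull}
Fix $d\geq0$. A module, not necessarily finitely generated, is \emph{small} if all its finitely generated submodules have dimension less than $d$. This does not depend on the open subgroup over which the module is considered. A submodule is \emph{dense} if the quotient is small, and \emph{saturated} if the quotient has no non-zero small submodule.

Let $M$ be pure of dimension $d$, with injective envelope $Q$. The \emph{hull} of $M$ is the submodule $E$ of $Q$ such that $E/M$ is the largest small submodule of $Q/M$. Neither $Q$ nor $Q/E$ has a non-zero small submodule. Over each $kG_n$, the module $Q$ is injective and $E$ is an essential extension of the noetherian module $M$. An \emph{atom of level $n$} is the saturation in $E$ of a critical $kG_n$-submodule.

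\begin{lem}
The following statements hold over $kG_n$.
\begin{enumerate}[{(}a{)}]
\item A submodule $E_1$ of $E$ is saturated if and only if, whenever $N'$ is dense in $N$, every map $N'\to E_1$ extends to $N$. The extension is unique.
\item Every non-zero submodule of an atom is dense in it. A non-zero map from an atom to $E$ is an isomorphism onto an atom.
\item If a sum of atoms is dense in a saturated submodule $E_1$, then $E_1$ is the direct sum of finitely many of these atoms.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Uniqueness holds because $E$ has no non-zero small submodule. If $E_1$ is saturated, extend the map to $N\to Q$; its image in $Q/E_1$ is small, hence zero. For the converse, extend the identity of $E_1$ to its saturation and use uniqueness.

(b) A non-zero submodule meets the critical module that defines the atom, so it is dense. Hence a non-zero map to $E$ is injective, and its image is saturated by (a).

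(c) Choose a maximal family of the given atoms whose sum is direct. It is finite, and its sum is saturated by (a). Each remaining atom meets this sum, so lies in it by (b). Thus the sum is both dense and saturated in $E_1$.
\end{proof}

\subsection{The space of types}\label{Space}
From now until \S\ref{Exist}, $M$ is a critical module of dimension $d$ with hull $E$. By Lemma \ref{Hull}, $E$ is a finite direct sum of $G$-translates of any one atom of level $n$. Similarly, for $l\geq n$, an atom of level $n$ is a finite direct sum of $G_n$-translates of an atom of level $l$.

Let $T_n$ be the finite set of isomorphism classes, or \emph{types}, of atoms of level $n$. We have an isotypic decomposition $E=\bigoplus_{\sigma\in T_n}E_\sigma$, with projections $e_\sigma$.

Suppose that two atoms $E_1,E_2$ of level $n$ contain isomorphic atoms of level $n+1$. The $p$-group $G_n/G_{n+1}$ acts on the non-zero space $\Hom_{kG_{n+1}}(E_1,E_2)$, so it fixes a non-zero vector. Hence $E_1\cong E_2$. This defines a surjection $T_{n+1}\to T_n$, and we put
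\[T:=\varprojlim T_n.\]
Write $\tau_n$ for the image of $\tau\in T$ in $T_n$. The group $G$ acts continuously and transitively on $T$, and the fibres of $T\to T_n$ are the $G_n$-orbits. The projections $e_\sigma$ define an action of $C(T)$ on $E$ which preserves every atom. The \emph{support} of $w\in E$ is the set of $\tau$ with $e_{\tau_n}w\neq0$ for all $n$. By compactness, a function that vanishes on the support of $w$ kills $w$.

\subsection{Modules that involve a type}\label{Involve}
A $kG_n$-module $P$ \emph{involves} $\sigma\in T_n$ if some submodule of $P$ has a non-zero map to $E_\sigma$. In that case every atom of type $\sigma$ contains a non-zero subquotient of $P$. An equivalent condition is that $P$ has a non-zero map to the $kG_n$-injective envelope of $E_\sigma$. So a finite direct sum involves $\sigma$ if and only if one of its summands does.

\begin{lem}
Let $\tau\in T$. If a $kG_n$-module $P$ involves $\tau_{n+1}$, then it involves $\tau_n$.
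\end{lem}
\begin{proof}
Let $Q$ be the $kG_n$-injective envelope of $E_{\tau_n}$. It is injective over $kG_{n+1}$ and contains $E_{\tau_{n+1}}$, so $\Hom_{kG_{n+1}}(P,Q)\neq0$. Take a non-zero vector of this space fixed by $G_n/G_{n+1}$.
\end{proof}

\subsection{The subspaces $\fk_\tau$}\label{Kernel}
\begin{defn}
For $\tau\in T$, let $S_\tau$ be the set of $x\in\fg$ with the following property: for every $n$ there is an $a$ such that $p^ax\in p^n\Lambda$ and $k[[G_n/\exp(\Zp p^ax)]]$ involves $\tau_n$. Let $\fk_\tau$ be the $\Qp$-span of $S_\tau$, and put
\[X=X(M):=\{\fk_\tau:\tau\in T\}.\]
\end{defn}

The set $S_\tau$ is stable under scalars, and $S_{g\tau}=\Ad(g)S_\tau$. So $X$ is a single $G$-orbit of subspaces of $\fg$, and it depends only on the similarity class of $M$. The map $T\to X$ is continuous, so $C(X)$ acts on $E$.

\begin{prop}
Let $H$ be a closed subgroup of $G$.
\begin{enumerate}[{(}a{)}]
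\item If $H$ fixes $w\in E$, then $\Lie H\subseteq\fk_\tau$ for every $\tau$ in the support of $w$.
\item If $M$ is similar to a subquotient of $k[[G/H]]^s$ for some $s$, then $\Lie H\subseteq\fk_\tau$ for some $\tau$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $P_n=k[[G_n/(G_n\cap H)]]$. If $P_n$ involves $\tau_n$ for all $n$, then $\Lie H\subseteq S_\tau$. In (a) this holds because $G_n\cap H$ fixes $e_{\tau_n}w$.

In (b), the module $k[[G/H]]$ involves some element of $T_n$. Over $kG_n$ it is a finite direct sum of $G$-translates of $P_n$, so $P_n$ involves some element of $T_n$. The non-empty closed sets $\{\tau:P_n\text{ involves }\tau_n\}$ decrease by Lemma \ref{Involve}, so they have a common point.
\end{proof}

\section{A boundedness theorem}\label{Bounded}

The aim of this section is to find a non-zero finitely generated submodule of $E$ that is stable under $C(X)$.

\subsection{A module of power series}\label{Series}
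Fix $\tau^0\in T$ and put $\fk=\fk_{\tau^0}$. We may assume that $X$ has more than one point, so that $0\neq\fk\neq\fg$. Choose a basis $x_1,\ldots,x_r$ of $\fk$ inside $S_{\tau^0}$, and complete it by $b_1,\ldots,b_{e-r}$ to a basis of $\fg$. Let $A$ be the $\Zp$-span of this basis, viewed as an \emph{abelian} pro-$p$ group. Writing $[a]$ for the group element $a\in A$, we have
\[R:=kA=k[[y_1,\ldots,y_r,t_1,\ldots,t_{e-r}]],\qquad y_i=[x_i]-1,\quad t_j=[b_j]-1.\]
Let $J$ be the maximal ideal of $R$. Choose $U=G_{l_0}$ which preserves $A$ and acts trivially on $A/pA$. For $l\geq l_0$ let $\cR_l$ be the Iwasawa algebra of $A\rtimes G_l$, and put $\cR=\cR_{l_0}$. Then \S\ref{Filt} applies to the $J$-adic filtration of $\cR_l$, and
\[B:=\gr_J\cR=kU[y,t].\]
Note that if $G_l$ acts trivially on $A/p^mA$, then it acts trivially on $R/J^{p^m}$.

Put $T'=U\tau^0$, and let $X'$ be its image in $X$. For $\tau=g\tau^0$ with $g\in U$, the elements $\Ad(g)x_i$ form a basis of $A\cap\fk_\tau$. Hence there are unique $s_{ij}(\tau)\in p\Zp$ with $x_i\equiv\sum_js_{ij}(\tau)b_j$ modulo $\fk_\tau$. These are continuous functions on $X'$ which separate its points. Let $\fp_\tau$ be the ideal of $R$ generated by the $[a]-1$ with $a\in A\cap\fk_\tau$. Then $R=k[[t]]\oplus\fp_\tau$, and the projections to $k[[t]]$ combine to a ring homomorphism
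\[\theta:R\to C(X')[[t]],\qquad \theta(t_j)=t_j,\quad\theta(y_i)=\prod_j(1+t_j)^{s_{ij}}-1.\]

Let $E'$ be an atom of level $l_0$ and type $\tau^0_{l_0}$, and write $E'_\sigma=e_\sigma E'$. Define
\[\cE:=E'[[t]],\]
and let $\cE^n$ consist of the series with no terms of degree less than $n$. If $G_l$ acts trivially on $R/J^n$, then $\mathfrak{a}_\sigma:=\fp_\tau+J^n$ depends only on $\sigma=\tau_l$. The map $\rho\otimes w\mapsto\theta(\rho)w$ identifies
\begin{equation}\label{quot}
\cE/\cE^n=\bigoplus_\sigma\,(R/\mathfrak{a}_\sigma)\otimes_kE'_\sigma
\end{equation}
with a quotient of $(R/J^n)\otimes_kE'=(\cR/J^n\cR)\otimes_{kU}E'$. The kernel is an $\cR$-submodule, because $g\fp_\tau=\fp_{g\tau}$. Passing to the limit, $\cE$ becomes an $\cR$-module containing the $kU$-module $E'$ as the constant series. Since $s_{ij}\in p\Zp$, the series $\theta(y_i)$ has no linear term. So $\gr\cE=k[t]\otimes_kE'$ is a $B$-module on which every $y_i$ acts as zero.

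Multiplication by $p$ on $A$ commutes with $U$. It therefore defines an injective endomorphism $\varphi$ of $\cR$ which is the identity on $kU$ and sends $[a]-1$ to $([a]-1)^p$. Define
\[\varphi:\cE\to\cE,\qquad\varphi\Big(\sum w_\alpha t^\alpha\Big)=\sum w_\alpha t^{p\alpha}.\]
This map is injective. It is induced by $\varphi\otimes1$ on each $(R/J^n)\otimes E'$, so $\varphi(\rho u)=\varphi(\rho)\varphi(u)$ for $\rho\in\cR$ and $u\in\cE$.

\subsection{Comparison with permutation modules}\label{Compare}
Let $l\geq l_0$ and $x\in A$, and put $y=[x]-1$. Let $P=k[[G_l/\exp(\Zp p^ax)]]$, for some $a$ with $p^ax\in p^l\Lambda$, and let $v$ be its canonical generator. Define
\[\cP:=(\cR_l\otimes_{kG_l}P)\,/\,\cR_l(y\otimes v).\]

\begin{lem}
Let $S$ be a submodule of $P$ and let $f:S\to E'$ be $kG_l$-linear. Then the submodule $\cR_lf(S)$ of $\cE$ is a subquotient of $\cP$.
\end{lem}
\begin{proof}
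Let $u\in\cR_l\otimes_{kG_l}S$ map to zero in $\cP$. We must show that it maps to zero in $\cE$. Fix $n$ and $\tau\in T'$. By compactness of $T'$, it is enough to find $h$ such that $e_{\tau_h}$ kills the image of $u$ in $\cE/\cE^n$.

For $h\geq l$, let $Z_h$ be the set of $g\in G_l$ such that $kG_hgv$ involves $\tau_h$. These closed sets decrease by Lemma \ref{Involve}, and any $g$ in their intersection satisfies $\Ad(g)x\in A\cap S_\tau$. Choose $m$ with $p^m\geq n$. By compactness, for $h$ large we have
\[\Ad(g)x\in(A\cap\fk_\tau)+p^mA\quad\text{for all }g\in Z_h,\]
and $G_h$ acts trivially on $R/J^n$. So $[\Ad(g)x]-1$ lies in $\mathfrak{a}:=\fp_\tau+J^n$ for all $g\in Z_h$.

The distinct modules $kG_hgv$ have direct sum $P$. Write $P=P_1\oplus P_2$, where $P_1$ is the sum of those with $g\in Z_h$ and $P_2$ is the sum of the others. The image of $\cR_l(y\otimes v)$ in $(R/J^n)\otimes P$ is
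\[\sum_{g\in G_l}([\Ad(g)x]-1)(R/J^n)\otimes kG_hgv.\]
Hence its image in $(R/\mathfrak{a})\otimes P$ lies in $(R/\mathfrak{a})\otimes P_2$, and the image of $u$ in $(R/\mathfrak{a})\otimes S$ lies in $(R/\mathfrak{a})\otimes(S\cap P_2)$. But $P_2$ does not involve $\tau_h$, so $e_{\tau_h}f(S\cap P_2)=0$. Now apply \eqref{quot}.
\end{proof}

\begin{prop}
Let $m\geq1$ and $l\geq l_0$, and suppose that $G_l$ acts trivially on $A/p^mA$. Let $\tau\in T'$ and $x\in A\cap S_\tau$, and put $y=[x]-1$. Then $E'_{\tau_l}$ has a dense finitely generated $kG_l$-submodule $N_0$ with the following property: for every submodule $N$ of $N_0$ there is a constant $c$ such that
\[y^n\,\cR_lN\subseteq J^{np^m-c}\,\cR_lN\quad\text{for all }n\geq0.\]
\end{prop}
\begin{proof}
Choose $a$ so that $P$ involves $\tau_l$. Write $E'_{\tau_l}$ as a direct sum of atoms. In each of them choose a non-zero image of a submodule of $P$, and let $N_0$ be the sum of these images. By the lemma, $\cR_lN$ is a subquotient of a finite direct sum of copies of $\cP$.

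The element $y$ is central modulo $J^{p^m}\cR_l$ and kills the generator of $\cP$, so $y\cP\subseteq J^{p^m}\cP$. As $R$ is commutative, $y^n\cP\subseteq J^{np^m}\cP$. The result follows from Lemma \ref{Filt}(a).
\end{proof}

\subsection{Purity}\label{Purity}
Apply Proposition \ref{Compare} with $m=1$, $l=l_0$ and $\tau=\tau^0$ to each of $x_1,\ldots,x_r$. Let $N$ be the intersection of the resulting dense submodules of $E'$, and put
\[\cM:=\cR N\subseteq\cE.\]
This is a non-zero finitely generated $\cR$-module, and $\varphi(\cM)\subseteq\cM$. We have $y_i^n\cM\subseteq J^{pn-c}\cM$ for all $n$. Therefore each $y_i$ acts nilpotently on $\gr\cM$, for any good filtration.

\begin{prop}
The module $\cM$ has a good filtration $F^\bullet$ with $J^n\cM\subseteq F^n$ such that no $\cM/F^n$ has a non-zero small $kU$-submodule.
\end{prop}
\begin{proof}
Let $W$ be a finitely generated $kU$-module, and let the $y_i$ act as zero on $k[t]\otimes W$. They form a central regular sequence in $B$. By \S\ref{Dim} and Rees's Lemma, $k[t]\otimes W$ has grade $j(W)+r$ over $B$, and it is pure if $W$ is. Put $j_0=e-d$. We obtain two facts.
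\begin{enumerate}[{(}i{)}]
\item A $B$-module generated by $W$, on which the $y_i$ act nilpotently, has grade at least $j(W)+r$. Indeed it has a finite filtration by quotients of $k[t]\otimes W$.
\item Every non-zero finitely generated $B$-submodule of $\gr\cE$ has grade $j_0+r$.
\end{enumerate}
By (i) and Lemma \ref{Filt}(b), $j(\cM)\geq j_0+r$. Let $\cM_1$ be a non-zero submodule of $\cM$, and take $n$ maximal with $\cM_1\subseteq\cE^n$. The inclusions $J^i\cM_1\subseteq\cE^{n+i}$ give a non-zero map $\gr_J\cM_1\to\gr\cE$, so $j(\cM_1)\leq j_0+r$ by (ii). Thus $\cM$ is pure of grade $j_0+r$.

By Lemma \ref{Filt}(c), $\gr_F\cM$ is pure of this grade for some good filtration $F^\bullet$. We shift it so that $J^n\cM\subseteq F^n$. By (i), a non-zero small $kU$-submodule of $F^n/F^{n+1}$ would generate a $B$-submodule of larger grade. So there is no such submodule, and the result follows.
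\end{proof}

\subsection{Comparison of two filtrations}\label{TwoFilt}
The next result is in the spirit of the comparisons between symbolic and ordinary powers in commutative algebra.

\begin{prop}
The filtration $\cM\cap\cE^n$ of $\cM$ is good.
\end{prop}
\begin{proof}
Clearly $J^n\cM\subseteq\cE^n$. For non-zero $u\in\cM$, let $o(u)$ be the largest $i$ with $u\in J^i\cM$. We need a constant $c_1$ such that $o(u)\geq n-c_1$ whenever $u\in\cE^n$. We will estimate $o(\varphi^ju)$ from both sides.

\emph{The upper bound.} The module $\cM$ is finitely generated over $\varphi(\cR)\cong\cR$, and $\varphi(\cM)$ is a $\varphi(\cR)$-submodule. By Lemma \ref{Filt}(a) there is a $c$ with
\[\varphi(\cM)\cap\varphi(J)^{i+c}\cM\subseteq\varphi(J^i\cM)\quad\text{for all }i\geq0.\]
Also $J^{p(i+e)}\subseteq\varphi(J)^iR$, and $\varphi$ is injective. So there is a $c_1\geq0$ with $o(\varphi u)\leq p\,o(u)+c_1$ for all non-zero $u$. By iteration,
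\begin{equation}\label{upper}
o(\varphi^ju)\leq p^j(o(u)+c_1)\quad\text{for all }j.
\end{equation}

\emph{The lower bound.} Let $u\in\cM\cap\cE^n$. Choose $m\geq1$ with $p^m>n$, and $l\geq l_0$ such that $G_l$ acts trivially on $A/p^mA$. For each $\sigma$ in the image of $T'$ in $T_l$, choose $g_\sigma\in U$ with $\sigma=(g_\sigma\tau^0)_l$, and put $y_{\sigma i}=[\Ad(g_\sigma)x_i]-1$. These $r$ elements generate $\fp_\sigma:=\fp_{g_\sigma\tau^0}$. Proposition \ref{Compare} gives dense $kG_l$-submodules $N_\sigma$ of $E'_\sigma$, which we may take inside $N$, and a constant $c'$ with
\begin{equation}\label{speed}
y_{\sigma i}^qN_\sigma\subseteq J^{qp^m-c'}\cM\quad\text{for all }\sigma,i,q.
\end{equation}

Lift $u$ to $\cR\otimes_{kU}N$. By \eqref{quot}, the class of this lift in $(R/J^n)\otimes N$ can be written as a finite sum $\sum\rho_{\sigma\nu}\otimes w_{\sigma\nu}$ with $\rho_{\sigma\nu}\in\fp_\sigma$ and $w_{\sigma\nu}\in E'_\sigma$. Let $\fb$ be the left ideal of all $b\in kG_l$ such that $bw_{\sigma\nu}\in N_\sigma$ for all $\sigma,\nu$. Then $kG_l/\fb$ is small. Since $G_l$ acts trivially on $R/J^n$,
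\[\fb u\subseteq J^n\cM+\sum_{\sigma,i}Ry_{\sigma i}N_\sigma.\]
Apply $\varphi^j$, where $q=p^j\geq c'$. It commutes with $\fb$, fixes $N_\sigma$ pointwise and sends $y_{\sigma i}$ to $y_{\sigma i}^q$. So \eqref{speed} gives
\[\fb\,\varphi^j(u)\subseteq J^{qn}\cM\subseteq F^{qn}.\]
By Proposition \ref{Purity}, $\varphi^j(u)\in F^{qn}$. As $F^\bullet$ is good, $o(\varphi^ju)\geq p^jn-c_2$ with $c_2$ independent of $j$. Comparing this with \eqref{upper} and letting $j\to\infty$ gives $o(u)\geq n-c_1$.
\end{proof}

\subsection{Coefficients}\label{Coeff}
By Proposition \ref{TwoFilt} and Lemma \ref{Filt}(b), the lowest degree forms of the elements of $\cM$ span a finitely generated $B$-submodule of $k[t]\otimes E'$. So their coefficients lie in a finitely generated $kU$-submodule $N^\sharp$ of $E'$. We use $\varphi$ again to reach the remaining coefficients.

\begin{prop}
We have $\cM\subseteq N^\sharp[[t]]$.
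\end{prop}
\begin{proof}
If not, there are a linear form $\lambda:E'\to k$ vanishing on $N^\sharp$ and an element $u\in\cM$ such that $\lambda(u)\in k[[t]]$ is non-zero. Let $n$ be the order of $\lambda(u)$, and let $W$ be the span of the coefficients of $u$ in degrees less than $n$. Then $\lambda(W)=0$. Choose $u$ so that $\dim W$ is minimal. By the choice of $N^\sharp$, $W\neq0$.

Let $w_1,\ldots,w_s$ be a basis of $W$. Write $u=\sum f_iw_i+u'$, where $u'\in\cE^n$ and the $f_i\in k[t]$ are non-zero of degree less than $n$. Let $\nu$ be the order of $f_1$. Then $\cM$ contains
\[\tilde u:=\varphi(f_1)u-f_1\varphi(u)=\sum_{i\geq2}\big(\varphi(f_1)f_i-f_1\varphi(f_i)\big)w_i+\varphi(f_1)u'-f_1\varphi(u').\]
Since $p\nu+n<\nu+pn$, the series $\lambda(\tilde u)$ has order exactly $p\nu+n$. The coefficients of $\tilde u$ in lower degrees lie in the span of $w_2,\ldots,w_s$. This contradicts minimality.
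\end{proof}

The substitution in the next proof is borrowed from Chai \cite{Ch}.

\begin{lem}
The coefficients of the series $\theta(\rho)$, for $\rho\in R$, span $C(X')$.
\end{lem}
\begin{proof}
Their span contains $1$ and separates points, so it is enough to show that it is closed under multiplication. Let $\mu$ be a linear form on $C(X')$ which vanishes on the span. For $\rho_1,\rho_2\in R$ put
\[\Phi(t,t')=\mu\big(\theta(\rho_1)(t)\,\theta(\rho_2)(t')\big)\in k[[t,t']].\]
For $q=p^j$ we have $\Phi(t,t^q)=\mu(\theta(\rho_1\varphi^j(\rho_2)))=0$. Suppose that $\Phi\neq0$. Take its non-zero component of bidegree $(\nu,n)$ with first $n$ and then $\nu$ minimal. If $q>\nu$, this component remains non-zero after the substitution $t'=t^q$, and all other components contribute in degrees greater than $\nu+qn$. This is a contradiction. So $\Phi=0$, and $\mu$ vanishes on all products of two coefficients.
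\end{proof}

\subsection{The boundedness theorem}\label{Bdd}
\begin{thm}
The hull $E$ has a non-zero finitely generated $kG$-submodule that is stable under $C(X)$.
\end{thm}
\begin{proof}
For $w\in N$ and $\rho\in R$ we have $\theta(\rho)w\in\cM$. So $C(X)N=C(X')N\subseteq N^\sharp$ by Proposition \ref{Coeff} and Lemma \ref{Coeff}. The $kG$-submodule generated by $C(X)N$ is stable under $C(X)$, and lies in the noetherian module $kG\,N^\sharp$.
\end{proof}

\section{The classification}\label{Class}

Keep $\fk=\fk_{\tau^0}$. Let $L$ be its stabiliser in $G$ and put $\fl=\Lie L$, so that $X=G/L$. Let $\widetilde M$ be any non-zero finitely generated $C(X)$-stable submodule of $E$, and let $V$ be its fibre at $\fk$. By Lemma \ref{Imprim}, $\widetilde M=\Ind_L^GV$. We do not yet know that $\fk$ is a subalgebra.

\subsection{Rapid convergence}\label{Rapid}
\begin{prop}
Let $x\in\fk$, $w\in V$ and $C\geq1$. Then $(\exp(qx)-1)w\in\fm^{Cq}\widetilde M$ for all large $q$.
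\end{prop}
\begin{proof}
Choose a basis $x_1,\ldots,x_r$ of $\fk$ in $S_{\tau^0}\cap\Lambda$. As $C$ is arbitrary, we may multiply $x$ by a power of $p$. Since $L$ preserves $\fk\cap\Lambda$, we may thus assume that $x\in\sum_i\Zp\Ad(g)x_i$ for every $g\in L$. Fix $j$ with $p^j>C$, and let $\fm_j\subseteq\fm^{p^j}$ be the maximal ideal of $kG_j$. Below, $q=p^a$ is large and the constants $c,c',c''$ do not depend on $q$.

Let $\sigma\in T_j$ with $e_\sigma w\neq0$. Because $w$ is supported at $\fk$, we have $\sigma=(g\tau^0)_j$ for some $g\in L$. Put $x_i'=\Ad(g)x_i$. For some $a_0$, each $P_i=k[[G_j/\exp(\Zp p^{a_0}x_i')]]$ involves $\sigma$. The element $\exp(qx_i')$ fixes the generator of $P_i$ and commutes with $G_j$ modulo $G_{a+j}$. Hence
\[(\exp(qx_i')-1)P_i\subseteq\fm_j^qP_i.\]
By Lemma \ref{Filt}(a), the same holds in any given subquotient of $P_i$ with $q-c$ in place of the exponent $q$. Taking sums over atoms and then the intersection over $i$, we find a dense $kG_j$-submodule $N_\sigma\subseteq\widetilde M$ of $E_\sigma$ with $(\exp(qx_i')-1)N_\sigma\subseteq\fm^{p^jq-c'}\widetilde M$ for all $i$. Modulo $G_{a+j}$, the element $\exp(qx)$ is a product of powers of the $\exp(qx_i')$. So
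\[(\exp(qx)-1)N_\sigma\subseteq\fm^{p^jq-c'}\widetilde M.\]

Let $\fb$ be the left ideal of all $b\in kG_j$ with $bw\in\sum N_\sigma$, so that $kG_j/\fb$ is small. As $\exp(qx)$ commutes with $kG_j$ modulo $\fm^{p^jq}$, we have
\begin{equation}\label{denominator}
b\,(\exp(qx)-1)w\in\fm^{p^jq-c'}\widetilde M
\end{equation}
for all $b\in\fb$, and hence for all $b\in kG_0\fb$.

By Lemma \ref{Filt}(c), $\widetilde M$ has a good $\fm$-filtration such that all associated primes of $\gr\widetilde M$ have dimension $d$. None of them contains $\gr(kG_0\fb)$, because $kG_0/kG_0\fb$ is small. By homogeneous prime avoidance, some $b\in kG_0\fb$ has a symbol which acts injectively on $\gr\widetilde M$. For this $b$, \eqref{denominator} gives $(\exp(qx)-1)w\in\fm^{p^jq-c''}\widetilde M$. The result follows because $p^j>C$.
\end{proof}

\subsection{A linear Artin--Rees bound}\label{Linear}
\begin{lem}
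In the setting of \S\ref{Filt}, suppose that $\Pi$ is uniform, and let $\fm_\Pi$ be the maximal ideal of $k\Pi$. For every finitely generated $k\Pi$-module $V$ there is a constant $C$ such that
\[J^aV\cap\fm_\Pi^{Ca+1}V\subseteq\fm_\Pi J^aV\quad\text{for all }a\geq0.\]
\end{lem}
\begin{proof}
Expand elements of $k\Pi$ as power series, using an ordered basis of $\Pi$ which ends with a basis of $K$. This shows that $J^i\cap\fm_\Pi^n=\fm_\Pi^{n-i}J^i$ for $n\geq i$.

Write $V=W/W'$ with $W$ free of finite rank. Give $W$ the $J$-adic filtration and $W'$ the induced one. Let $\overline\fm$ be the maximal ideal of $k(\Pi/K)$. The ideal that it generates in the polynomial ring $\gr_Jk\Pi$ has a noetherian Rees ring. So there is a $c$ with
\[\gr W'\cap\overline\fm^{\,b}\gr W\subseteq\overline\fm^{\,b-c}\gr W'\quad\text{for all }b.\]

Put $C=c+1$ and $n=Ca+1$. Let $u\in J^aW$ have image in $\fm_\Pi^nV$. For $0\leq i\leq a$ we construct $u_i\in J^iW\cap\fm_\Pi^{n-ic}W$ with $u-u_i\in W'$. The element $u_0$ exists by assumption. For $i<a$, the class of $u-u_i$ in $\gr^iW$ is that of $-u_i$, so it lies in $\gr^iW'\cap\overline\fm^{\,n-ic-i}\gr^iW$. It is therefore the class of some $h\in\fm_\Pi^{n-ic-i-c}(W'\cap J^iW)$, and we take $u_{i+1}=u_i+h$. Finally $u_a\in J^aW\cap\fm_\Pi^{a+1}W=\fm_\Pi J^aW$.
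\end{proof}

\subsection{The action on the fibre}\label{Trivial}
\begin{thm}
The subspace $\fk$ is an ideal of $\fl$, and it acts trivially on $V$. Every vector of $E$ supported at $\fk$ is fixed by $\fk$.
\end{thm}
\begin{proof}
The group $\Pi=L\cap G_0=\exp(\fl\cap\Lambda)$ is uniform, and $L\cap G_n=\Pi^{p^n}$. Let $x\in\fk$, $0\neq w\in V$ and $c\geq0$. By Proposition \ref{Rapid} and \eqref{powers}, for $a$ large the vectors $\exp(p^ax)w$ and $w$ have the same non-zero image in $\widetilde M/(G_{a+c}-1)\widetilde M$. By Lemma \ref{Imprim}, $\exp(p^ax)\in G_{a+c}L$. Taking logarithms gives $x\in\fl+p^c\Lambda$. Since $c$ is arbitrary, $x\in\fl$. So $\fk$ is an ideal of $\fl$.

Now $\exp(p^ax)\in\Pi$ for $a$ large, and Lemma \ref{Imprim} gives
\begin{equation}\label{fibre}
(\exp(p^ax)-1)w\in(\Pi^{p^{a+c}}-1)V\subseteq\fm_\Pi^{p^{a+c}}V.
\end{equation}
Put $K=\exp(\fk\cap\Lambda)$ and $J_K=(K-1)k\Pi$, and let $C$ be the constant of Lemma \ref{Linear}. If $x_1,\ldots,x_r$ is a basis of $\fk\cap\Lambda$, then
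\[J_K^{rq}\subseteq(K^q-1)k\Pi=\sum_ik\Pi\,(\exp(qx_i)-1).\]
Apply \eqref{fibre} to the $x_i$ and to a finite generating set of $V$, with $p^c>Cr$. For large $q$ we get $J_K^{rq}V\subseteq\fm_\Pi^{Crq+1}V$. By Lemma \ref{Linear} and Nakayama's Lemma, $J_K^{rq}V=0$. So an open subgroup of $K$ acts trivially on $V$.

If $w\in E$ is non-zero and supported at $\fk$, then $kGw$ is stable under $C(X)$. The last assertion follows by taking $\widetilde M=kGw$.
\end{proof}

\subsection{Existence of the cuspidal pair}\label{Exist}
\begin{prop}
The module $M$ is similar to $\Ind(\fk,V)$ for a cuspidal pair with $\fk\in X(M)$. All non-zero finitely generated $kL$-submodules of the fibre of $E$ at $\fk$ are similar to $V$.
\end{prop}
\begin{proof}
A module $\widetilde M=\Ind_L^GV$ as above exists by Theorem \ref{Bdd}. Being a non-zero finitely generated submodule of $E$, it is critical and similar to $M$. So $V$ is critical. By Theorem \ref{Trivial}, $\fk$ is a subalgebra which acts trivially on $V$.

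Suppose that a module similar to $V$ has a non-zero vector $w$ with stabiliser $H$. Then $\Ind_L^G(kLw)$ is a quotient of $k[[G/H]]$ and has a submodule similar to $M$. So $\dim H\leq\dim\fk$ by Proposition \ref{Kernel}(b), and the pair is cuspidal.

For the last assertion, enlarge $\widetilde M$ so that it contains the given submodule. Its fibre is still critical.
\end{proof}

\subsection{Modules induced from cuspidal pairs}\label{Converse}
\begin{prop}
Let $(\fk,V)$ be any cuspidal pair. Then $P=\Ind(\fk,V)$ is critical, $\fk\in X(P)$, and $V$ is supported at $\fk$ for the action of $C(X(P))$.
\end{prop}
\begin{proof}
Put $L=N_G(\fk)$ and $Y=G/L$. The module $P$ is pure by \S\ref{Dim}; let $\widehat P$ be its hull. The action of $C(Y)$ on $P$ extends to $\widehat P$ by Lemma \ref{Hull}(a). Since $V$ is critical, Lemma \ref{Imprim} shows that
\begin{equation}\label{dense}
\text{every non-zero $C(Y)$-stable $kG$-submodule of $\widehat P$ is dense.}
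\end{equation}
Let $M$ be a critical submodule of $P$. Its saturation $E$ in $\widehat P$ is a hull of $M$. Let $T$ and $X$ be the sets attached to $M$.

By \eqref{dense}, a finite sum of modules $fE$ with $f\in C(Y)$ is dense. By Lemma \ref{Hull}, for large $n$ the module $\widehat P$ is therefore a finite direct sum of atoms with types in $T_n$. The isotypic projections define an action of $C(T)$, and hence of $C(X)$, on $\widehat P$. This action commutes with $C(Y)$. There is a $kG_n$-linear embedding of $\widehat P$ in a finite direct sum of copies of $E$, and it respects $C(T)$. So Proposition \ref{Kernel}(a) and the last assertion of Theorem \ref{Trivial} hold in $\widehat P$.

Consider the vectors $w\in\widehat P$ for which $C(X)w$ lies in a finitely generated submodule. They form a $C(Y)$-stable $kG$-submodule, which is non-zero by Theorem \ref{Bdd}. Applying Lemma \ref{Imprim} to its intersection with $P$, we find such a vector $w\neq0$ in $V$. Then $kG\,C(X)w$ is finitely generated and stable under both $C(X)$ and $C(Y)$. Let $V_1$ be its fibre at the base point of $Y$. It is a critical $kL$-module by \eqref{dense}. It contains $w$, so it is similar to $V$.

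The algebra $C(X)$ acts on $V_1$. Its $L$-invariant idempotents separate the $L$-orbits in $X$, and act as $0$ or $1$ because $V_1$ is indecomposable. So the action factors through the functions on a single orbit. By Lemma \ref{Imprim}, applied to $L$, some non-zero $w_1\in V_1$ is supported at a point $\fk'\in X$. Hence $\fk'$ fixes $w_1$. The stabiliser of $w_1$ lies in $L$, because $w_1$ is supported at the base point of $Y$. Since the pair is cuspidal, $\dim\fk'\leq\dim\fk$.

On the other hand $\fk$ acts trivially on $V$. By Proposition \ref{Kernel}(a), every $\tau$ in the support of a vector of $V$ satisfies $\fk\subseteq\fk_\tau$, and hence $\fk=\fk_\tau$. So $X=Y$, and the two actions of $C(Y)$ agree on $V$. They therefore agree on $P=kG\,V$. Thus $E\cap P$ is stable under $C(Y)$, and it is dense by \eqref{dense}. So $E=\widehat P$, and the proposition follows.
\end{proof}

\subsection{Proof of the main results}
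\begin{proof}[Proof of Theorem \ref{ThmA}]
Criticality is part of Proposition \ref{Converse}, and existence is Proposition \ref{Exist}. Suppose that $M$ is similar to $\Ind(\fk,V)$. Then their hulls are isomorphic by Lemma \ref{Hull}(a). By Proposition \ref{Converse}, $\fk\in X(M)$ and $V$ embeds in the fibre of $E$ at $\fk$. Since $X(M)$ is one conjugacy class, uniqueness follows from Proposition \ref{Exist}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Every non-zero quotient of $M$ has a critical submodule $M_1$, and $M_1$ is a subquotient of some $k[[G/H]]^s$. By Proposition \ref{Kernel}(b), some $\fk\in X(M_1)$ contains $\Lie H$. By Proposition \ref{Exist} and conjugation, a non-zero submodule of $M_1$ embeds in $\Ind(\fk,V)$ for a cuspidal pair with this $\fk$. We build the filtration from the bottom in this way; the process stops because $M$ is noetherian.
\end{proof}

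\section{Applications}\label{Appl}

\subsection{$\Gamma$-invariant ideals}\label{Ideals}
Let $\Gamma$ be a compact $p$-adic analytic group acting continuously on $G$ by automorphisms. For a $\Lie\Gamma$-stable subalgebra $\fn$ of $\fg$, put
\[\mathfrak{z}(\fn):=\{a\in\fg:[a,\fn]+(\Lie\Gamma)\cdot a\subseteq\fn\}.\]
Thus $\mathfrak{z}(\fn)/\fn$ is the space of $\Lie\Gamma$-fixed points in the normaliser of $\fn$ modulo $\fn$.

\begin{thm}
Let $I$ be a $\Gamma$-invariant left ideal of $kG$. There is a chain $I=I_0\subset\cdots\subset I_s=kG$ of $\Gamma$-invariant left ideals with the following property. For each $i\geq1$ there are a $\Lie\Gamma$-stable subalgebra $\fn$, a closed subgroup $Z$ of $G$ with Lie algebra $\mathfrak{z}(\fn)$, and a finitely generated $kZ$-module $V$ on which $\fn$ acts trivially, such that $I_i/I_{i-1}$ embeds in a finite direct sum of $\Gamma$-twists of $\Ind_Z^GV$ with cokernel of smaller dimension.
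\end{thm}
\begin{proof}
Put $\mathcal{G}=G\rtimes\Gamma$, and apply Theorem \ref{ThmB} to the quotient $kG/I$ of $k[[\mathcal{G}/\Gamma]]$. A subalgebra $\fk$ containing $\Lie\Gamma$ has the form $\fn\oplus\Lie\Gamma$, where $\fn=\fk\cap\fg$ is $\Lie\Gamma$-stable. The group $L=N_{\mathcal{G}}(\fk)$ has Lie algebra $\mathfrak{z}(\fn)\oplus\Lie\Gamma$. Put $Z=L\cap G$. Since $\fk$ acts trivially on $V$, this module is finitely generated over $kZ$. As $GL$ is open in $\mathcal{G}$, Mackey's formula shows that the restriction of $\Ind(\fk,V)$ to $G$ is a finite direct sum of $\Gamma$-twists of $\Ind_Z^GV$.

The cokernel has smaller dimension because $\Ind(\fk,V)$ is critical. Here it does not matter whether dimension is computed over $k\mathcal{G}$ or over $kG$: for a module finitely generated over $kG$, an open subgroup of $\Gamma$ acts trivially on the $\fm$-adic graded module.
\end{proof}

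\subsection{The characteristic support}\label{Support}
Suppose from now on that $G=G_0$ is uniform, so that $\gr kG=\Sym(k\otimes\Lambda/p\Lambda)$. As in \cite{AW}, the characteristic support $\Ch(M)$ is the set of graded primes containing the annihilator of $\gr M$. For a subalgebra $\fn$, let $\overline\fn$ be the image of $\fn\cap\Lambda$ in $\Lambda/p\Lambda$, and let $G_\fn=\exp(\fn\cap\Lambda)$. This is a uniform subgroup, and
\begin{equation}\label{grperm}
\gr k[[G/G_\fn]]=\gr kG/(\overline\fn).
\end{equation}

\begin{cor}
Suppose that $\fg$ has no trivial $\Lie\Gamma$-composition factor, and let $I$ be a proper $\Gamma$-invariant left ideal of $kG$.
\begin{enumerate}[{(}a{)}]
\item There are $\Lie\Gamma$-stable subalgebras $\fn_1,\ldots,\fn_s$ such that
\[\Ch(kG/I)=\bigcup_{i=1}^s\{P:\overline{\fn}_i\subseteq P\}.\]
\item If $0$ and $\fg$ are the only $\Lie\Gamma$-stable subalgebras, then $I$ is zero or has finite codimension. In particular, if $\fg$ is simple, then every non-zero two-sided ideal of $kG$ has finite codimension.
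\end{enumerate}
\end{cor}
\begin{proof}
(a) In Theorem \ref{Ideals} we now have $\mathfrak{z}(\fn)=\fn$. So $Z$ is open in $G_\fn$ and $V$ is finite dimensional. Hence $\Ind_Z^GV$ has a finite filtration with factors $k[[G/G_\fn]]$, and by \eqref{grperm} its support is the linear subspace defined by $\overline\fn$. The same holds for its $\Gamma$-twists, and these subspaces all have the same dimension. Passing to a submodule with cokernel of smaller dimension does not change their union.

(b) If $I\neq0$, then $\delta(kG/I)<\dim G$, so no $\fn_i$ is zero. Hence every $\fn_i$ equals $\fg$, and $\delta(kG/I)=0$. For the last assertion let $\Gamma=G$ act by conjugation.
\end{proof}

\subsection{Just infinite permutation modules}\label{JustInf}
An infinite dimensional module is \emph{just infinite} if all its non-zero submodules have finite codimension. By duality, $k[[G/H]]$ has this property if and only if $G/H$ is infinite and every proper $G$-stable subspace of $C(G/H)$ is finite dimensional.

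\begin{thm}
Let $G$ be uniform and let $\fh$ be a proper subalgebra of $\fg$. Then $k[[G/G_\fh]]$ is just infinite if and only if $\fh$ is a maximal subalgebra.
\end{thm}
\begin{proof}
If $\fh\subsetneq\fn\subsetneq\fg$, then $k[[G/G_\fn]]$ is a proper infinite dimensional quotient.

Suppose that $\fh$ is maximal, and put $n=\dim\fg/\fh$. By \eqref{grperm}, $k[[G/G_\fh]]$ is critical of dimension $n$, so we may assume that $n\geq2$. Then $\fh$ is not an ideal, so it is its own normaliser. Apply Theorem \ref{ThmB} to a proper quotient. A factor with $\fk=\fh$ would have dimension at least $n$, which is impossible. So $\fk=\fg$ for every factor, and the quotient is finite dimensional.
\end{proof}

\begin{thebibliography}{DDMS}

\bibitem[A1]{A1} K. Ardakov, \emph{The controller subgroup of one-sided ideals in completed group rings}, Contemp. Math. \textbf{562} (2012), 11--26.

\bibitem[A2]{A2} K. Ardakov, \emph{Prime ideals in nilpotent Iwasawa algebras}, Invent. Math. \textbf{190} (2012), 439--503.

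\bibitem[AB]{AB} K. Ardakov and K. A. Brown, \emph{Ring-theoretic properties of Iwasawa algebras: a survey}, Doc. Math., Extra Volume Coates (2006), 7--33.

\bibitem[AW]{AW} K. Ardakov and S. J. Wadsley, \emph{$\Gamma$-invariant ideals in Iwasawa algebras}, J. Pure Appl. Algebra \textbf{213} (2009), 1852--1864; arXiv:0808.2311.

\bibitem[AWZ]{AWZ} K. Ardakov, F. Wei and J. J. Zhang, \emph{Reflexive ideals in Iwasawa algebras}, Adv. Math. \textbf{218} (2008), 865--901.

\bibitem[BZ]{BZ} I. N. Bernstein and A. V. Zelevinsky, \emph{Representations of the group $GL(n,F)$, where $F$ is a non-archimedean local field}, Russian Math. Surveys \textbf{31} (1976), 1--68.

\bibitem[Bj]{Bj} J.-E. Bj\"ork, \emph{The Auslander condition on Noetherian rings}, Lecture Notes in Math. \textbf{1404}, Springer, 1989, 137--173.

\bibitem[Ch]{Ch} C.-L. Chai, \emph{A rigidity result for $p$-divisible formal groups}, Asian J. Math. \textbf{12} (2008), 193--202.

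\bibitem[DDMS]{DDMS} J. D. Dixon, M. P. F. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, second edition, Cambridge University Press, 1999.

\bibitem[F]{F} S. L. Fernando, \emph{Lie algebra modules with finite dimensional weight spaces, I}, Trans. Amer. Math. Soc. \textbf{322} (1990), 757--781.

\bibitem[JW]{JW} A. Jones and W. Woods, \emph{New directions in the study of prime ideals in rational, nilpotent Iwasawa algebras}, arXiv:2603.26626.

\bibitem[LV]{LV} H. Li and F. Van Oystaeyen, \emph{Zariskian filtrations}, Kluwer, 1996.

\bibitem[M]{M} S. Mann, \emph{Faithfulness of generalised Verma modules for Iwasawa algebras}, arXiv:2202.08170.

\end{thebibliography}

\end{document}
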